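\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sd}{\mathbb S^d}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Liouville Conformal Field Theory on spheres\\ beyond the Seiberg bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The correlation functions of Liouville Conformal Field Theory on even-dimensional spheres have been constructed under the Seiberg bounds $\alpha_i<Q/2$ and $\sum_i\alpha_i>Q$. We remove the bound on the sum. In every dimension, even or odd, and for every subcritical coupling, they extend meromorphically to a complex neighbourhood of all of $(-\infty,Q/2)^N$, with poles on explicit hypersurfaces. The proof rests on an expansion to all orders of the Laplace transform of Gaussian Multiplicative Chaos.

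We then show that in every dimension $d\ge3$ one of these poles lies on a quadric, and that no meromorphic extension to $\C^N$ exists. This disproves the higher-dimensional DOZZ formula proposed in the physics literature.
\end{abstract}

\section{Introduction}
\subsection{Liouville Conformal Field Theory in higher dimension}

Liouville Conformal Field Theory (LCFT in what follows) originates in Polyakov's work \cite{Pol81} on random surfaces. David, Kupiainen, Rhodes and Vargas \cite{DKRV16} constructed it on the two-dimensional sphere by means of Gaussian Multiplicative Chaos (GMC). Kupiainen, Rhodes and Vargas \cite{KRV} then proved that its three-point function is given by the DOZZ formula. That formula is meromorphic on $\C^3$, although the path integral converges only on a bounded set of real weights.

Levy and Oz \cite{LO18} proposed a higher-dimensional version of the theory, in which the GJMS operator and the $\mathcal Q$-curvature replace the Laplacian and the Gauss curvature. Its correlation functions on even-dimensional spheres were constructed by Cercl\'e \cite{Cer}. Dello Schiavo, Herry, Kopfer and Sturm \cite{DHKS} defined the Liouville measure on a large class of even-dimensional manifolds, and its semi-classical limit was obtained in \cite{GKS}. Furlan and Petkova \cite{FP18} put forward a DOZZ formula in even dimension, which was carried over to odd dimension in \cite[Equation (62)]{KLO}. It is built from double Gamma functions of affine forms in the weights, so it too is meromorphic on $\C^3$.

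\subsection{Correlation functions and the Seiberg bounds}

Let $b\in(0,1)$ be the coupling constant and $Q=b+\frac1b$. The main theorem of \cite[Section 3.2]{Cer} constructs the correlation function of Vertex Operators with weights $\alpha_1,\dots,\alpha_N$ under the \emph{Seiberg bounds}
\begin{equation}\label{eq:seiberg}
s:=\sum_{i=1}^N\alpha_i-Q>0\qquad\text{and}\qquad \alpha_i<\frac Q2\quad\text{for all }i.
\end{equation}
When $s>0$ and some $\alpha_i\ge Q/2$, the regularized correlation function tends to zero. When $s\le 0$, the integral over the constant mode of the field diverges. Writing the result as a moment of GMC relaxes the condition $s>0$ to $-s<\min(\frac1b,\min_i(Q-2\alpha_i))$, see \cite{DKRV16} and \cite[Section 4.1]{Cer}. This is still a bounded set of weights, and beyond it the moment is infinite.

Continuations past this set have relied on low dimension. There are exact three-point formulas for $d=2$ \cite{KRV} and $d=1$ \cite{RZ}, and a scattering theory for $d=2$ \cite{GKRV}. The first singularity is described by the tail asymptotics of GMC, obtained with a power-saving error for $d=2$ in \cite{RV19} and to leading order in any dimension in \cite{Won}. Chatterjee and Witten \cite[Section 2.7]{CW} observe that the further non-perturbative poles of the DOZZ formula have no clear probabilistic interpretation. A semi-classical discussion of them is given in \cite{DE}.

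In this document we prove that, for every $d\ge1$ and $b\in(0,1)$, the correlation functions continue meromorphically to all weights $\alpha_i<Q/2$, with no condition on $s$, and we locate the possible poles (Theorem~\ref{thm:main}). To our knowledge this is new for $d\ge3$, and also for general $N$ when $d\le2$. The DOZZ formula suggests a stronger statement, namely a meromorphic continuation to $\C^N$. We prove that this is false for every $d\ge3$, $b\in(0,1)$ and $N\ge3$ (Theorem~\ref{thm:nodozz}). In particular the formulas of \cite{FP18,KLO} do not give the three-point function of the theory.

The proof of Theorem~\ref{thm:main} iterates, over all scales, a polymer expansion of the kind used in constructive field theory \cite{Bry}. The scales are summed by a renewal equation. Renewal theory has been used before to find the leading tail of a chaos \cite{Gol,BJ,Won}. The passage to complex weights combines an argument from \cite[Section 6]{KRV} with the classical proof of the cross theorem for separately analytic functions \cite{JP}.

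\section{The correlation functions and their continuation}

This section collects the probabilistic tools, recalls the definition of the correlation functions and states our two theorems. Throughout, $d\ge1$, $b\in(0,1)$ and $\gamma^2=2db^2$. The sphere $\Sd\subset\R^{d+1}$ carries the Euclidean distance $|x-y|$ and its surface measure.

\subsection{Probabilistic background}
\subsubsection{Gaussian Multiplicative Chaos}

We absorb $\gamma$ into the fields. The chaos of a Gaussian field $X$ with covariance $\gamma^2\ln\frac1{|u-v|}+O(1)$ is thus the measure $e^{X-\frac12\E X^2}du$. Set
\[
\xi(q)=dbq(Q-bq)=\Big(d+\frac{\gamma^2}2\Big)q-\frac{\gamma^2}2q^2,\qquad \kappa_\alpha(q)=\xi(q)-2db\alpha q .
\]
For integers $k\ge0$ and $\Re\alpha<Q/2$ define, with the principal square root,
\[
p_k=\frac{Q+\sqrt{Q^2-4+4k/d}}{2b},\qquad q_k(\alpha)=\frac{Q-2\alpha+\sqrt{(Q-2\alpha)^2+4k/d}}{2b}.
\]
For real $\alpha$ these are the larger roots of $\xi(p)=d-k$ and of $\kappa_\alpha(q)=-k$. In particular $p_0=b^{-2}$ and $q_0(\alpha)=(Q-2\alpha)/b$.

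Besides Girsanov's theorem, we use the following standard facts about a chaos on a $d$-dimensional cube or ball \cite{Kah,RV14,BP}. The constants in them depend on the field only through a bound on the term $O(1)$.
\begin{itemize}
\item[(G1)] The chaos has no atoms. The mass of a non-empty open set has finite moments of every order $p<b^{-2}$, including negative orders.
\item[(G2)] If $\alpha<Q/2$ and $0<p<\min(b^{-2},q_0(\alpha))$, the integral of $|u|^{-2db\alpha}$ against the chaos over $\{|u|\le\eps\}$ has $p$-th moment at most $C\eps^{\kappa_\alpha(p)}$.
\item[(G3)] Adding a constant $v$ to the covariance multiplies the $q$-th moment of any integral against the chaos by $e^{v(q^2-q)/2}$.
\end{itemize}

\subsubsection{A decomposition of the field}

Let $G(x,y)=\ln\frac1{|x-y|}+C_d$ be normalized to have mean zero on $\Sd$. It acts on spherical harmonics of degree $l\ge1$ as a positive constant times $\Gamma(l)/\Gamma(l+d)$ \cite{Bec}. The field of LCFT, multiplied by $db$, has covariance $\gamma^2G$.

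Put $D=d+1$. Fix a smooth, radial, non-negative, positive definite function $K$ on $\R^D$, supported in the unit ball, with $K(0)=1$. Let $X_{t,t'}$ be the Gaussian field on $\R^D$ with covariance $\gamma^2\int_t^{t'}K(e^r(x-y))\,dr$, independent for disjoint intervals $(t,t')$, and let $X=X_{0,\infty}$. The field $X_{t,t'}$ is smooth for $t'<\infty$. The field $X_{t,\infty}$ has the law of $X(e^t\cdot)$, and its restrictions to sets at mutual distance at least $e^{-t}$ are independent.

The kernel $\int_{-\infty}^0(K(e^r(x-y))-1)\,dr$ is smooth, rotation invariant, and non-negative on measures of total mass zero. After subtracting its mean on $\Sd$ and multiplying by $\gamma^2$, it is therefore the covariance of a smooth field $W$ on $\Sd$, which we take independent of $X$. A change of variable in $r$ shows that $X+W$ has covariance $\gamma^2G$ plus a constant on $\Sd$. By (G3) this constant does not affect our statements, so we let $M$ be the chaos of $X+W$ on $\Sd$.

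\subsection{Statement of the results}

Fix distinct points $x_1,\dots,x_N\in\Sd$ and $\mu>0$. For $\alpha\in(-\infty,Q/2)^N$ and $\Re q<0$ set
\[
a_i=2db\alpha_i,\qquad Z_\alpha=\int_{\Sd}\prod_{i=1}^N|y-x_i|^{-a_i}M(dy),\qquad f(\alpha,q)=\Gamma(-q)\,\E[Z_\alpha^q].
\]
Under \eqref{eq:seiberg}, the correlation function of \cite[Sections 3.2 and 3.3]{Cer} equals
\begin{equation}\label{eq:correl}
\mathcal C(\alpha):=\Big\langle\prod_{i=1}^NV_{\alpha_i}(x_i)\Big\rangle=e^{P(\alpha)}\mu^{-s/b}f(\alpha,-s/b).
\end{equation}
Here $P$ is a polynomial of degree two, which depends on the points and on normalizations and plays no role below. In odd dimension we take \eqref{eq:correl} as the definition, in agreement with \cite[Equation (58)]{KLO}.

For $J\subset\{1,\dots,N\}$ let $\Lambda_J$ be the set of functions
\[
\rho(\alpha)=n+p_{k_1}+\dots+p_{k_m}+\sum_{i\in J'}q_{l_i}(\alpha_i),\qquad J'\subset J,\quad n,m,k_j,l_i\in\Z_{\ge0},
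\]
and let $\Lambda=\Lambda_{\{1,\dots,N\}}$. On a compact subset of $\{\Re\alpha_i<Q/2\}$, only finitely many of them take a value with real part below a given bound.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $b\in(0,1)$. There is a connected open set $\Omega\subset\{\Re\alpha_i<Q/2\}$ containing $(-\infty,Q/2)^N$ such that $f$ extends meromorphically to $\Omega\times\C$. Its poles lie on the hypersurfaces $q=\rho(\alpha)$, $\rho\in\Lambda$.

For $N\ge3$ the correlation function $\mathcal C$ therefore extends meromorphically to $\Omega$, and its poles lie on the hypersurfaces
\[
\sum_{i=1}^N\alpha_i-Q+b\rho(\alpha)=0,\qquad\rho\in\Lambda.
\]
\end{theorem}

When all $k_j$ and $l_i$ vanish one finds the hyperplanes $-s=nb+\frac mb+\sum_{i\in J'}(Q-2\alpha_i)$, familiar from the DOZZ formula. The curved hypersurfaces do not occur in that formula. Our second result shows that they do occur in higher dimension.

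\begin{theorem}\label{thm:nodozz}
Let $d\ge3$, $b\in(0,1)$ and $N\ge3$. The continuation of $\mathcal C$ has a pole along a non-empty open subset of the quadric
\begin{equation}\label{eq:quadric}
(\alpha_1+\dots+\alpha_N-Q)(\alpha_2+\dots+\alpha_N-\alpha_1)=\frac2d .
\end{equation}
No meromorphic function on $\C^N$ agrees with $\mathcal C$ on the set \eqref{eq:seiberg}.
\end{theorem}

In terms of the conformal dimension $\Delta_\alpha=d\alpha(Q-\alpha)$, Equation \eqref{eq:quadric} reads $\Delta_{\alpha_1}=\Delta_{\alpha_2+\dots+\alpha_N}+2$. The condition $d\ge3$ is sharp, since for $d=1,2$ the three-point function is meromorphic on $\C^3$ \cite{RZ,KRV}.

\section{Expansion for a small cosmological constant}

In this section the weights are real, and we often write $\rho$ for $\rho(\alpha)$. The goal is to describe, to all orders, the divergence that the bound $s>0$ was meant to prevent.

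\begin{theorem}\label{thm:expansion}
Let $\alpha\in(-\infty,Q/2)^N$ and $A>0$. There are polynomials $P_\rho$ such that, for every $A'<A$,
\[
\E\big[\exp(-e^cZ_\alpha)\big]=\sum_{\rho\in\Lambda,\ \rho<A}e^{\rho c}P_\rho(c)+O(e^{A'c})\qquad\text{as }c\to-\infty .
\]
For fixed $A$, their degrees are bounded locally uniformly in $\alpha$.
\end{theorem}

Fix $\delta$ with $0<\delta<\min(1,\min_iq_0(\alpha_i))$. All non-zero elements of $\Lambda$ exceed $\delta$. We will prove the theorem for a class of functionals that is stable under subdivision, gaining $\delta$ orders at a time.

\subsection{Shapes and their functionals}
\subsubsection{Definitions}

A \emph{cell} is a closed $d$-dimensional face of the cubic lattice $\Z^D$. A \emph{shape} $S$ is a finite non-empty set of cells, with union $\bar S$, together with \emph{marks} $o_i\in\bar S\cap\Z^D$, $i\in J$. We require that no cell contain two marks, and we allow $J=\emptyset$.

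An \emph{embedding} of $S$ is a smooth map $\psi:\Theta\times\R^D\to\R^D$, where $\Theta$ is a compact convex polytope of parameters, such that
\[
|\psi_\theta(u)-\psi_\theta(v)|\ge|u-v|\qquad\text{for }u,v\in\bar S .
\]
Let $M^\psi$ be the chaos of $X\circ\psi_\theta$ with respect to Lebesgue measure on $\bar S$. Given a function $h$ that is smooth on each cell separately, set
\[
I_C=\int_Ce^{h(u)}\prod_{i\in J}|\psi_\theta(u)-\psi_\theta(o_i)|^{-a_i}M^\psi(du),\qquad
U_S=\prod_{C\in S}(e^{-I_C}-1),\qquad F_S(\theta,h)=\E\, U_S .
\]
Disjoint cells are at distance at least $1$, so the masses of pairwise disjoint cells are independent.

\begin{defi}
A family of smooth functionals $F(\theta,h)$ is \emph{tame} if for each $j\ge0$ there are $m$ and $C$ with the following property. Every derivative of order $j$ of every member, taken in $\theta$ and in directions of $h$ of $C^m$ norm at most one, is bounded by $C\exp(C\|h\|_{C^m})$.

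We write $F=O(e^{pc})$ if the family $\{e^{-pc}F(\theta,h+c):c\in\R\}$ is tame.

We say that $F$ has an \emph{expansion below $A$} if there is a finite sum
\[
\Pi(c)=\sum_{\Re\rho<A}\ \sum_{l\ge0}e^{\rho c}c^lF_{\rho,l}(\theta,h)
\]
with tame coefficients such that $\{e^{-A'c}(F(\theta,h+c)-\Pi(c)):c\le0\}$ is tame for every $A'<A$. The $\rho$ are its \emph{exponents} and the largest $l$ is its \emph{degree}.
\end{defi}

An expansion is unique. If also $F=O(e^{pc})$ for some $p<A$, the restriction $c\le0$ can be dropped for $A'$ close to $A$. These properties are preserved by differentiation, and by smooth parameter-dependent changes of variable and shifts in $h$. By Fernique's theorem, they are also preserved by adding a smooth Gaussian field to $h$ and taking the expectation.

There is a gain for products. Suppose $F_1,\dots,F_r$, with $r\ge2$, are $O(e^{\delta c})$ and have expansions $\Pi_j$ below $A$ with real exponents larger than $\delta$. Then
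\begin{equation}\label{eq:product}
F_1\cdots F_r\text{ has an expansion below }A+\delta,
\end{equation}
obtained by truncating $\Pi_1\cdots\Pi_r$. Indeed $\prod F_j-\prod\Pi_j=\sum_j\Pi_1\cdots\Pi_{j-1}(F_j-\Pi_j)F_{j+1}\cdots F_r$.

The following a priori bound is proved in Appendix~\ref{app:apriori}.

\begin{lemma}\label{lem:apriori}
If $S$ contains $r\ge1$ pairwise disjoint cells, then $F_S=O(e^{pc})$ for all $p\in[0,r\delta]$. If $S$ has no marks, this holds for all $p\in[0,r]$.
\end{lemma}

\subsubsection{Refinements and scaling}

Let $L\in\{2,3\}$ and $\eps=L^{-n}$. A \emph{refinement} of $S$ at level $n$ is a set $T$ of $d$-dimensional faces of $\eps\Z^D$ such that each lies in a cell of $S$ and each cell of $S$ contains at least one of them. Define $U_T$ from the masses of these faces as above. Expanding the product gives
\begin{equation}\label{eq:refine}
U_S=\sum_TU_T ,
\end{equation}
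the sum being over all refinements at level $n$.

Any set of such faces can be written $z+\eps T_0$ with $z\in\eps\Z^D$ and $T_0$ a shape. The marks of $T_0$ come from the marks of $S$ lying in that set. Its embedding is
\[
\psi^{z,\eps}_\theta(u)=\frac{\psi_\theta(z+\eps u)-\psi_\theta(z)}\eps=\int_0^1D\psi_\theta(z+t\eps u)\,u\,dt ,
\]
which is smooth in $(\theta,z,\eps)$ up to $\eps=0$.

Let $z_j+\eps T_j$ be the connected components of a refinement $T$. They are at mutual distance at least $\eps$, so
\begin{equation}\label{eq:factor}
\E[U_T\mid X_{0,n\ln L}]=\prod_jF_{T_j}(\theta,h_j).
\end{equation}
Here $h_j(u)$ is the sum of $h(z_j+\eps u)$, of $X_{0,n\ln L}(\psi_\theta(z_j+\eps u))$, and of a deterministic smooth function of $(\theta,u)$. The latter includes the weights of the marks outside the component.

Let $Y,Y_1,Y_2,\dots$ be independent copies of $X_{0,\ln L}$, and put
\[
\cW_n=\sum_{m=1}^nY_m(L^{-m}\cdot),\qquad\beta=\Big(d+\frac{\gamma^2}2-a\Big)\ln L .
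\]
Suppose that $S$ has no marks, and take $a=0$; or that its only mark is $o_i=z$, and take $a=a_i$. By stationarity and scaling, the masses of the subcells of $z+\eps T_0\subset\bar S$ have the same joint law as those of $T_0$, with embedding $\psi^{z,\eps}$ and function
\begin{equation}\label{eq:scaling}
h(z+\eps\,\cdot)+\cW_n\circ\psi_\theta^{z,\eps}-n\beta .
\end{equation}
Note that $\E\,e^{q(Y(0)-\beta)}=L^{-\chi(q)}$, where $\chi=\xi$ in the first case and $\chi=\kappa_{\alpha_i}$ in the second.

\subsubsection{Summation over the scales}

We now consider functionals $H(w)=H(\theta,h;w)$ of one more variable $w$, a smooth function on a fixed closed ball of $\R^D$ centred at $0$. Tameness is understood jointly in $(\theta,h,w)$, and the constant $c$ is added to $w$.

Fix $0<p_-<p_+<A$ and a set $E\subset(0,\infty)$. Call $H$ \emph{admissible} if it is $O(e^{pc})$ for $p\in[p_-,p_+]$ and has an expansion below $A$ with exponents in $E$. Call a sequence $(H_n)$ \emph{regular} if for every $m\ge0$
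\[
H_n=\sum_{l<m}L^{-nl}H^{(l)}+L^{-nm}R_{m,n},
\]
where the $H^{(l)}$ are admissible and the $R_{m,n}$ are admissible uniformly in $n$. The next lemma is proved in Appendix~\ref{app:renewal}.

\begin{lemma}\label{lem:renewal}
Let $(H_n)$ be regular, and let $\sigma\in\Z$ satisfy $\sigma+\chi>0$ on $[p_-,p_+]$. Then
\[
\cS_\sigma(c)=\sum_{n\ge1}L^{-n\sigma}\,\E\,H_n(c-n\beta+\cW_n)
\]
is $O(e^{pc})$ for $p\in[p_-,p_+]$. It has an expansion below $A$ with exponents in $E\cup \mathcal Z_L$, where
\[
\mathcal Z_L=\Big\{q:\ \Re q>p_+,\ \chi(q)+\sigma'\in\tfrac{2\pi i}{\ln L}\Z\ \text{ for some integer }\sigma'\ge\sigma\Big\}.
\]
The degree increases by an amount bounded in terms of $A$, $\sigma$ and the size of the coefficients of $\chi$.
\end{lemma}

The non-real points of $\mathcal Z_L$ come from the discretization, and this is why we use two values of $L$. If $q\in\mathcal Z_2\cap\mathcal Z_3$, then $\Im\chi(q)=0$ because $\ln2/\ln3$ is irrational. Hence $\chi(q)=-\sigma'$ for an integer $\sigma'\ge\sigma$. Since $\chi$ is a concave quadratic and $\chi(p_+)>-\sigma'$,
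\begin{equation}\label{eq:twobases}
\text{every }q\in\mathcal Z_2\cap\mathcal Z_3\text{ is the larger real root of }\chi(q)=-\sigma'\text{ for some integer }\sigma'\ge\sigma .
\end{equation}

\subsection{The induction}

\begin{prop}\label{prop:shapes}
For every $A>0$, every shape $S$ with marks indexed by $J$ and every embedding, $F_S$ has an expansion below $A$ with exponents in $\Lambda_J\setminus\{0\}$. Its degree is bounded in terms of $d,b,A,\delta$ and $\max_i|\alpha_i|$.
\end{prop}

\begin{proof}
For $A=\delta$ this follows from Lemma~\ref{lem:apriori}, with $\Pi=0$. We assume the statement for some $A\ge\delta$ and prove it for $A+\delta$.

Call an unmarked shape \emph{small} if its cells have a common point. Call a marked shape \emph{small} if some mark lies in all its cells; it then has no other mark. We use the same words for refinements.

Take $L=2$ and $n$ with $2^n\delta/3\ge A+\delta$. A refinement $T$ of any shape at level $n$ gives a term $\E\,U_T$ with the required expansion in each of the following two cases.
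\begin{itemize}
\item[(a)] $T$ is disconnected. This follows from \eqref{eq:factor}, \eqref{eq:product} and the induction hypothesis. Different components carry different marks, so the sums of exponents lie in $\Lambda_J$.
\item[(b)] $T$ is connected and has diameter at least $1$ in the supremum norm. It then contains at least $2^n/3$ pairwise disjoint cells, and Lemma~\ref{lem:apriori} gives the expansion with $\Pi=0$.
\end{itemize}

\emph{Step 1: $S$ is unmarked and not small.} Boxes that meet pairwise have a common point, so $S$ has two disjoint cells. Every refinement at level $n$ therefore falls under (a) or (b), and we conclude by \eqref{eq:refine}.

\emph{Step 2: $S$ is unmarked and small.} Let $L\in\{2,3\}$. For a small shape $B$, let $N_B$ be the sum of $\E\,U_T$ over the refinements $T$ of $B$ at level $1$ that are not small. By Lemma~\ref{lem:apriori}, $N_B=O(e^{pc})$ for $p\in[0,2]$. Together with Step 1, this shows that $N_B$ has an expansion below $\max(A+\delta,2)$ with exponents in $\Lambda_\emptyset\setminus\{0\}$.

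Apply \eqref{eq:refine} one level at a time, subdividing only the small refinements. A small refinement can only come from a small one, so
\[
F_S=\sum_{n=0}^{m-1}\ \sum_{B\text{ small, level }n}N_B\ +\sum_{B\text{ small, level }m}\E\,U_B .
\]
We first let $m\to\infty$. We have $|e^{-I}-1+I|\le I\min(1,I)$, and $|U_B|\le I_C\min(1,I_{C'})$ for distinct $C,C'\in B$. Each subcell belongs to boundedly many small $B$. Hence $\sum_BU_B$ equals $-\mathbf 1_{|S|=1}I_{\bar S}$ up to an error of at most $C I_{\bar S}\min(1,\max_{C'} I_{C'})$, where $I_{\bar S}$ is the total mass. By (G1) and dominated convergence,
\begin{equation}\label{eq:step2}
F_S=-\mathbf 1_{|S|=1}\int_{\bar S}e^h\,du+N_S+\sum_{n\ge1}\ \sum_{B\text{ small, level }n}N_B .
\end{equation}

Write $B=z+\eps B_0$, where $\eps=L^{-n}$ and $z$ is the coordinatewise lowest point common to the cells of $B$. There are finitely many possible $B_0$. Whether $z+\eps B_0$ refines $S$ depends only on $B_0$ and on the open face $\mathfrak f$ of $\Z^D$ that contains $z$. Fix an allowed pair $(B_0,\mathfrak f)$ and let $j=\dim\mathfrak f\le d$.

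Consider the polytope of pairs $(z,\eps)$ with $0\le\eps\le\frac12$ and $z\in\bar{\mathfrak f}$ at distance at least $\eps$ from the relative boundary of $\mathfrak f$. On this polytope, each cell of $z+\eps B_0$ stays inside a fixed cell of $S$. Thus $\psi^{z,\eps}_\theta$ is an embedding of $B_0$ with parameters $(\theta,z,\eps)$, and
\[
H^{z,\eps}(w)=N_{B_0}\big((\theta,z,\eps),\,h(z+\eps\,\cdot)+w\circ\psi_\theta^{z,\eps}\big)
\]
is admissible, smoothly in $(z,\eps)$, for any choice of $1<p_-<p_+<\min(2,b^{-2})$.

For a smooth function $g$ on this polytope, the Euler--Maclaurin formula expands $\eps^j\sum_{z\in\mathfrak f\cap\eps\Z^D}g(z,\eps)$ to any order in $\eps$. The coefficients and the remainder are linear in $g$ and controlled by finitely many derivatives of $g$. So $H_n=\eps^j\sum_zH^{z,\eps}$ is a regular sequence.

By \eqref{eq:scaling}, the pair $(B_0,\mathfrak f)$ contributes $\cS_{-j}(c)$ to \eqref{eq:step2} evaluated at $h+c$. Lemma~\ref{lem:renewal} applies because $\xi>d$ on $(1,b^{-2})$. Hence $F_S$ has an expansion below $A+\delta$ with exponents in $(\Lambda_\emptyset\setminus\{0\})\cup\mathcal Z_L$, with $\mathcal Z_L$ taken for $\sigma=-d$. This holds for both values of $L$. By uniqueness and \eqref{eq:twobases}, the only new exponents are the $p_k$.

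\emph{Step 3: $S$ is marked and not small.} Take $L=2$ and $n$ as before. Disconnected refinements fall under (a). Connected refinements that contain no mark are covered by \eqref{eq:factor} and Steps 1 and 2. If a connected refinement contains a mark, it also meets a cell of $S$ not containing that mark, so it falls under (b).

\emph{Step 4: $S$ is small with mark $o_i$.} We may assume $o_i=0$. Let $L\in\{2,3\}$. The only refinement at level $n$ all of whose cells contain $0$ is $L^{-n}S$. Let $N_S$ be the sum of $\E\,U_T$ over the other refinements at level $1$. Each of these is unmarked, or marked and not small. By Steps 1--3, $N_S$ has an expansion below $A+\delta$ with exponents in $\Lambda_{\{i\}}\setminus\{0\}$.

By (G2), $\E\,U_{L^{-n}S}\to0$. With \eqref{eq:scaling} this gives
\[
F_S(\theta,h+c)=N_S(\theta,h+c)+\cS_0(c),\qquad H_n(w)=N_S\big((\theta,\eps),h(\eps\,\cdot)+w\circ\psi^{0,\eps}_\theta\big)\Big|_{\eps=L^{-n}} .
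\]
The sequence $(H_n)$ is regular by Taylor's formula in $\eps\in[0,1]$. Apply Lemma~\ref{lem:renewal} with $\chi=\kappa_{\alpha_i}$ and $[p_-,p_+]=[\delta/2,\delta]$. By \eqref{eq:twobases}, the only new exponents are the $q_k(\alpha_i)$.

It remains to bound the degrees. Only products of fewer than $(A+\delta)/\delta$ factors contribute to an expansion below $A+\delta$. Each use of Lemma~\ref{lem:renewal} adds a bounded amount. The bound on the degree therefore propagates through the four steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Let $\Sigma$ be the boundary of $[-m,m]^D$, with $m$ an integer large enough that $\Sigma$ contains lattice points $o_1,\dots,o_N$, no two in the same cell. Compose the radial projection with a diffeomorphism of $\Sd$ to get a bi-Lipschitz map $\Phi:\Sigma\to\Sd$ with $\Phi(o_i)=x_i$. When $d=1$ we first label the $o_i$ in the appropriate cyclic order. The map $\Phi$ extends smoothly to $\R^D$, and $\psi=e^t\Phi$ is an embedding for $t$ large.

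The field $X_{t,\infty}\circ\Phi$ has the law of $X\circ\psi$. Given $X_{0,t}$ and $W$, the variable $Z_\alpha$ is therefore distributed as $\sum_{C\subset\Sigma}I_C$, where $h$ is $(X_{0,t}+W)\circ\Phi$ plus a deterministic function that is smooth on each cell. Hence
\[
\E[\exp(-e^cZ_\alpha)]=1+\sum_{S}\E\,F_S(h+c).
\]
The sum is over the non-empty sets of cells of $\Sigma$, and the weights of the marks outside $\bar S$ are absorbed in $h$. Proposition~\ref{prop:shapes} concludes the proof.
\end{proof}

\section{Continuation of the correlation functions}

We now turn the expansion into a continuation, first in $q$ and then jointly in $(\alpha,q)$.

\subsection{Continuation in the moment}

For real $\alpha$ and $\Re q<0$ we have $f(\alpha,q)=\int_\R e^{-qc}\,\E[\exp(-e^cZ_\alpha)]\,dc$. This is the integral over the constant mode of the field. Its part over $c>0$ is entire in $q$, since $Z_\alpha$ has all negative moments. Let $\Pi$ be the finite sum in Theorem~\ref{thm:expansion}. Then
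\begin{equation}\label{eq:finitepart}
f(\alpha,q)=\int_\R e^{-qc}\Big(\E[\exp(-e^cZ_\alpha)]-\mathbf 1_{c<0}\Pi(c)\Big)dc+\int_{-\infty}^0e^{-qc}\,\Pi(c)\,dc .
\end{equation}
The first term is holomorphic for $\Re q<A$ and the second is a rational function of $q$. So $f(\alpha,\cdot)$ is meromorphic on $\C$, with poles among the $\rho(\alpha)$. In $\{\Re q<A\}$ their orders are bounded locally uniformly in $\alpha$.

\subsection{Continuation in the weights}

The next lemma follows the argument of \cite[Theorem 6.1]{KRV}.

\begin{lemma}\label{lem:holo}
Every $\alpha^0\in(-\infty,Q/2)^N$ has a complex neighbourhood $\mathcal U$ such that $f$ extends holomorphically to $\mathcal U\times\{\Re q<0\}$.
\end{lemma}

\begin{proof}
For large integers $t$ let $B_t=\{y\in\Sd:\min_i|y-x_i|\ge e^{-t}\}$, and set
\[
\Xi_t=\gamma^{-2}\sum_ia_i(X_{0,t}+W)(x_i),\qquad \mathcal D_t(\alpha)=e^{\Xi_t-\frac12\E[\Xi_t^2]},\qquad f_t=\E[\mathcal D_t(\alpha)M(B_t)^q].
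\]
The function $f_t$ is entire in $(\alpha,q)$. For $y\in B_t$, the covariance of $\Xi_t$ with $(X+W)(y)$ is $\sum_ia_i(\ln\frac1{|y-x_i|}+c_0)$, where $c_0$ does not depend on $t$. For real $\alpha$ and $\Re q<0$, Girsanov's theorem then shows that $f_t\to e^{c_0q\sum a_i}\E[Z_\alpha^q]$. It also shows that $f_t=\E[\mathcal D_{t+1}(\alpha)M(B_t)^q]$, and this identity extends to complex $\alpha$ by analyticity.

We have $|\mathcal D_{t+1}(\alpha)|\le e^{Ct|\Im\alpha|^2}\mathcal D_{t+1}(\Re\alpha)$. For $x,y>0$ and $\Re q<0$ we have $|(x+y)^q-x^q|\le C_q\,y^{\delta/2}x^{\Re q-\delta/2}$, where $\delta$ is chosen as in the previous section for $\alpha^0$. Apply Girsanov's theorem with the weights $\Re\alpha$, then the Cauchy--Schwarz inequality, (G1) and (G2). This gives
\[
|f_{t+1}-f_t|\le C\exp\Big(C't|\Im\alpha|^2-\frac t2\min_i\kappa_{\Re\alpha_i}(\delta)\Big),
\]
with $C$ locally bounded in $(\alpha,q)$ and $C'$ independent of them. The right-hand side is summable for $\alpha$ near $\alpha^0$.
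\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a closed polydisc $\mathcal V\subset\mathcal U\cap\{\Re\alpha_i<Q/2\}$ centred at $\alpha^0$, and let $\mathcal V'$ be the open polydisc of half the radius. Given $A>1$, set $\mathcal P_A(\alpha,q)=\prod_\rho(q-\rho(\alpha))^m$. The product is over the finitely many $\rho\in\Lambda$ that take a value below $A$ on $\mathcal V\cap\R^N$. By \eqref{eq:finitepart}, we can choose $m$ so that $\mathcal P_Af(\alpha,\cdot)$ is holomorphic on $\{\Re q<A\}$ for all $\alpha\in\mathcal V\cap\R^N$.

Write $\mathcal P_Af=\sum_nc_n(\alpha)(q+1)^n$ and $u_n=\frac1n\ln|c_n|$. The $u_n$ are plurisubharmonic. Cauchy's estimates give $u_n\le\ln2+C/n$ on $\mathcal V$, and $\limsup_n u_n\le-\ln A$ at every point of $\mathcal V\cap\R^N$.

For $\alpha\in\mathcal V'$, apply the sub-mean value inequality in each variable, using the harmonic measure of the upper or lower half-disc that contains $\alpha_i$, or the Dirac mass if $\alpha_i$ is real. The product of these measures gives $\mathcal V\cap\R^N$ a mass at least $\omega>0$, where $\omega$ depends only on $N$. Fatou's lemma yields
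\[
\limsup_nu_n\le\ln2-\omega\ln A\qquad\text{on }\mathcal V' .
\]
By Hartogs' lemma, the series converges locally uniformly on $\mathcal V'\times\{|q+1|<A^\omega/2\}$. Letting $A\to\infty$ extends $f$ meromorphically to $\mathcal V'\times\C$, with poles only on the hypersurfaces $q=\rho(\alpha)$.

The intersection of two such polydiscs is convex and, if non-empty, contains real points. The extensions therefore agree on overlaps, and we take for $\Omega$ the union of the $\mathcal V'$.

For $N\ge3$ the set \eqref{eq:seiberg} is non-empty, and $s+b\rho>0$ on it for every $\rho\in\Lambda$. So the hyperplane $q=-s/b$ is not contained in the polar set, and \eqref{eq:correl} extends meromorphically to $\Omega$.
\end{proof}

\section{Failure of the DOZZ formula in dimension three and higher}

In this section $d\ge3$ and $N\ge3$. We compute the residue of $f$ at $q=q_2(\alpha_1)$ in a range where it is given by convergent expectations, and deduce Theorem~\ref{thm:nodozz}.

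\subsection{Choice of the weights}

Since $d\ge3$, we can choose a non-integer $q^*$ with
\[
\max\Big(1,\frac2{db^2}\Big)<q^*<\frac1{b^2}.
\]
Define $\alpha_1^*$ by $q_0(\alpha_1^*)=q^*-\frac2{db^2q^*}$. Then $q_0(\alpha_1^*)>q^*-1>0$ and $q_2(\alpha_1^*)=q^*$. The condition $s=-bq^*$ becomes
\begin{equation}\label{eq:simplex}
\alpha_2^*+\dots+\alpha_N^*=\frac{Q-bq^*}2-\frac1{dbq^*}=\frac{\xi(q^*)-2}{2dbq^*}.
\end{equation}
This number is positive because $\xi(q^*)>d$. Let $\alpha_2^*,\dots,\alpha_N^*$ be any positive numbers satisfying \eqref{eq:simplex}. Then $q_0(\alpha_i^*)>q^*$ for $i\ge2$. We can therefore fix $q^+>q^*$ such that, for all real $\alpha$ near $\alpha^*$,
\begin{equation}\label{eq:qplus}
q_2(\alpha_1)<q^+<\min\Big(b^{-2},\ q_0(\alpha_1)+1,\ q_3(\alpha_1),\ \min_{i\ge2}q_0(\alpha_i)\Big).
\end{equation}

Use stereographic coordinates $y\in\R^d$ in which $x_1=0$. For $i\ge2$ put $z_i=x_i/|x_i|^2$ in these coordinates, with $z_i=0$ if $x_i=\infty$. The $z_i$ are distinct.

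\subsection{The residue at level two}

\begin{prop}\label{prop:residue}
For real $\alpha$ near $\alpha^*$, the function $f(\alpha,\cdot)$ has at most a simple pole at $q_2(\alpha_1)$. At $\alpha=\alpha^*$ its residue is a non-zero multiple of
\begin{equation}\label{eq:residue}
\mathcal R=J_0\Big|\sum_{i\ge2}a_iz_i\Big|^2-(d-2)J_1\sum_{i\ge2}a_i|z_i|^2 ,
\end{equation}
where $J_0\in\R$ and $J_1>0$ do not depend on $\alpha_2^*,\dots,\alpha_N^*$.
\end{prop}

\begin{proof}
We work in the strip $0<p:=\Re q<q^+$.

\emph{A difference estimate.} Let $\nu\le\nu'$ be finite measures, and put $I=\nu(1)$ and $I^{\rm out}=\nu'(1)-I$. Let $H(\nu)=\nu(1)^{q-m}\nu(\eta_1)\cdots\nu(\eta_m)$ with bounded functions $\eta_j$. Differentiating along the segment from $\nu$ to $\nu'$ gives
\begin{equation}\label{eq:diff}
|H(\nu')-H(\nu)|\le C\big((I^{\rm out})^p+\mathbf 1_{p>1}I^{\rm out}I^{p-1}\big).
\end{equation}

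Suppose $I$ is the weighted chaos mass of a ball around $x_1$ whose closure contains no other $x_i$, and $I^{\rm out}$ is the mass of part of its complement. Then the right-hand side of \eqref{eq:diff} is integrable. For the first term this follows from (G1), (G2) and \eqref{eq:qplus}. For the second, write $I=I'+I''$, where $I'$ is the mass of the ball of half the radius. We have $I^{\rm out}(I'')^{p-1}\le(I^{\rm out}+I'')^p$, which is integrable for the same reason. Girsanov's theorem gives $\E[I^{\rm out}(I')^{p-1}]\le C\,\E[I^{\rm out}]\,\E[(I')^{p-1}]$, which is finite because $p-1<q_0(\alpha_1)$.

Let $I$ be the contribution to $Z_\alpha$ of $\{|y|<2^{-n_0}\}$, with $n_0$ large. By the above, $\E[Z_\alpha^q-I^q]$ is holomorphic in the strip. It is thus enough to continue $\E[I^q]$.

\emph{An exactly scale invariant field.} Put $\varphi(y)=\frac12\ln(1+|y|^2)$. In our coordinates $G=\ln\frac1{|y-y'|}+\varphi(y)+\varphi(y')+\text{const}$. We claim that on the closed unit ball there is a field $\mathsf Y$ with covariance $\gamma^2\ln\frac1{|y-y'|}+\text{const}$, together with jointly Gaussian variables $\cN(\eta)$, linear and continuous in $\eta\in C^\infty$, such that $\E[\cN(\eta)\mathsf Y(y)]=\eta(y)$.

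To see this, let $X'$ have covariance $\gamma^2(G+1)$ on $\Sd$. By the formula for the eigenvalues of $G$, its Cameron--Martin space is $H^{d/2}(\Sd)$. Extending functions linearly from the ball to the sphere, we obtain variables $\cN'(\eta)$ with $\E[\cN'(\eta)X'(y)]=\eta(y)$ on the ball. With $\zeta$ an independent standard Gaussian variable, take
\[
\mathsf Y=X'-\cN'(\gamma^2\varphi)+\zeta,\qquad \cN(\eta)=\cN'(\eta)+\E[\cN'(\eta)\cN'(\gamma^2\varphi)]\,\zeta .
\]

The field $\mathsf Y+\cN(\gamma^2\varphi)$ has covariance $\gamma^2G$ up to a constant. Let $M_{\mathsf Y}$ be the chaos of $\mathsf Y$ with respect to Lebesgue measure. We use (G3), Girsanov's theorem and the expression $2^de^{-2d\varphi}dy$ of the surface measure. For real $0<q<q_0(\alpha_1)$ they give
\[
\E[I^q]=e^{\pi(q)}\,\E\Big[\Big(\int_{|y|<2^{-n_0}}|y|^{-a_1}e^{\ell(y)+\tau\varphi(y)}M_{\mathsf Y}(dy)\Big)^q\Big],
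\]
where $\pi$ is a polynomial and
\[
\ell(y)=-\frac12\sum_{i\ge2}a_i\ln\big(1-2y\cdot z_i+|y|^2|z_i|^2\big),\qquad
\tau=\sum_{i=1}^Na_i-2d+\gamma^2(q-1)=2db(s+bq).
\]

\emph{Telescoping.} Let $\nu_r=\mathbf 1_{|u|<r}|u|^{-a_1}M_{\mathsf Y}(du)$. The field $\mathsf Y(\eps\,\cdot)$ has the law of $\mathsf Y$ plus an independent Gaussian constant of variance $\gamma^2\ln\frac1\eps$. Telescope over the balls of radius $2^{-n}$, whose moments tend to zero by (G2). For real $0<q<q_0(\alpha_1)$ we get
\begin{equation}\label{eq:telescope}
\E[I^q]=e^{\pi(q)}\sum_{n\ge n_0}2^{-n\kappa_{\alpha_1}(q)}\Psi(q,2^{-n}),
\end{equation}
where, with $\cN_\eps=\cN(\varphi(\eps\,\cdot))$,
\[
\Psi(q,\eps)=\E\Big[e^{\tau\cN_\eps-\frac{\tau^2}2\E\cN_\eps^2}\Big(\nu_1\big(e^{\ell(\eps\cdot)}\big)^q-\nu_{1/2}\big(e^{\ell(\eps\cdot)}\big)^q\Big)\Big].
\]
Here Girsanov's theorem has been used to trade the factor $e^{\tau\varphi}$ for the Gaussian exponential.

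This formula for $\Psi$ makes sense in the whole strip. Indeed, the integrand and its $\eps$-derivatives are bounded by the right-hand side of \eqref{eq:diff} times finite sums of variables $e^{\cN(\eta)}$ with $\eta$ real. By Girsanov's theorem, such a factor changes the masses only by bounded factors. Taylor's formula with integral remainder gives
\[
\Psi(q,\eps)=\Psi_0(q)+\eps\Psi_1(q)+\eps^2\Psi_2(q)+O(\eps^3)
\]
locally uniformly in the strip, with all terms holomorphic.

Insert this in \eqref{eq:telescope}. The remainder is summable, because $\Re\kappa_{\alpha_1}(q)\ge\kappa_{\alpha_1}(p)>-3$. The other terms are geometric series with denominators $1-2^{-\kappa_{\alpha_1}(q)-j}$, $j=0,1,2$. At $q_2(\alpha_1)$ only the term $j=2$ is singular. It has at most a simple pole, with residue a non-zero multiple of $\Psi_2$. The factor $\Gamma(-q)$ is holomorphic and non-zero near $q^*$.

\emph{The coefficient $\Psi_2$.} At $(\alpha^*,q^*)$ we have $\tau=0$. A direct computation gives
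\[
v:=\nabla\ell(0)=\sum_{i\ge2}a_iz_i,\qquad\Delta\ell(0)=-(d-2)\sum_{i\ge2}a_i|z_i|^2 .
\]
Expand $\nu_r(e^{\ell(\eps\cdot)})^{q^*}$ to second order in $\eps$ and use the rotation invariance of $M_{\mathsf Y}$. This yields
\[
\Psi_2(q^*)=\frac{q^*}{2d}\Big[\big(\Delta\ell(0)+|v|^2\big)J_1+(q^*-1)|v|^2J_2\Big],
\]
with
\begin{align*}
J_1&=\E\big[\nu_1(1)^{q^*-1}\nu_1(|u|^2)-\nu_{1/2}(1)^{q^*-1}\nu_{1/2}(|u|^2)\big],\\
J_2&=\E\big[\nu_1(1)^{q^*-2}|\nu_1(u)|^2-\nu_{1/2}(1)^{q^*-2}|\nu_{1/2}(u)|^2\big].
\end{align*}
Both are finite by \eqref{eq:diff}. Since $q^*>1$, the integrand of $J_1$ is almost surely positive. This proves \eqref{eq:residue} with $J_0=J_1+(q^*-1)J_2$.
\end{proof}

\subsection{The obstruction to a global continuation}

\begin{proof}[Proof of Theorem~\ref{thm:nodozz}]
We first choose $\alpha^*$ with $\mathcal R\ne0$. Suppose that $\mathcal R$ vanishes for all positive solutions of \eqref{eq:simplex}. Being a polynomial, it then vanishes on the whole affine space \eqref{eq:simplex}. Along the line $(a_2+t,a_3-t)$ the coefficient of $t^2$ is $J_0|z_2-z_3|^2$, so $J_0=0$. Since $(d-2)J_1\neq0$, putting all the weight on a single index $i\ge2$ gives $z_i=0$. This holds for $i=2$ and $i=3$, which contradicts $z_2\ne z_3$.

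Fix such an $\alpha^*$. By \eqref{eq:qplus}, and because $q^*$ is not an integer, the only hypersurface $q=\rho(\alpha)$ through $(\alpha^*,q^*)$ is $q=q_2(\alpha_1)$. By Theorem~\ref{thm:main}, $(q-q_2(\alpha_1))^mf$ is holomorphic near that point for some $m\ge1$. If $m\ge2$, Proposition~\ref{prop:residue} shows that this function vanishes at the nearby real points of the hypersurface. It then vanishes on the hypersurface, and $m$ can be lowered. Hence
\[
f(\alpha,q)=\frac{g(\alpha,q)}{q-q_2(\alpha_1)},\qquad g\text{ holomorphic},\quad g(\alpha^*,q^*)\ne0 .
\]
Setting $q=-s/b$, we see that $\mathcal C$ has a pole along the smooth hypersurface $s+bq_2(\alpha_1)=0$ near $\alpha^*$. On it we have $\kappa_{\alpha_1}(-s/b)=-2$, that is $s(s+Q-2\alpha_1)=2/d$. This is Equation~\eqref{eq:quadric}.

Now suppose that a meromorphic function on $\C^N$ agrees with $\mathcal C$ on the set \eqref{eq:seiberg}. It then agrees with our continuation on $\Omega$. Its polar set is an analytic set that contains an open subset of the quadric. The quadric is a connected complex manifold, isomorphic to $\C^*\times\C^{N-2}$, so the polar set contains all of it.

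However, the quadric meets the set \eqref{eq:seiberg}. Take $\alpha_1\in(1,Q/2)$, and let $s>0$ solve $s(s+Q-2\alpha_1)=2/d$, so that $s<1<\alpha_1$. Take $\alpha_2=\dots=\alpha_N$ with sum $Q+s-\alpha_1<Q$. These weights satisfy \eqref{eq:seiberg}, and $\mathcal C$ is holomorphic near them by Lemma~\ref{lem:holo}. This is a contradiction.
\end{proof}

\section{Perspectives}
\subsection{The natural domain of the correlation functions}

Theorem~\ref{thm:main} covers all real weights $\alpha_i<Q/2$, but only a complex neighbourhood of them. We have not proved that $\Omega$ can be taken to be the whole tube $\{\Re\alpha_i<Q/2\}$. The function $q_2$ has branch points at $Q/2\pm i\sqrt{2/d}$, on the boundary of this tube. For $d\ge3$, the proof of Theorem~\ref{thm:nodozz} suggests that a maximal continuation lives on a ramified cover of $\C^N$.

\subsection{The exact set of poles}

Theorem~\ref{thm:main} gives a set containing the poles, and we do not claim that all of them occur. For $d=2$ and $N=3$, the DOZZ formula shows that many cancel. Formula \eqref{eq:residue} isolates one mechanism behind this: its second term vanishes in the plane, where the logarithm is harmonic. It would be interesting to determine which poles survive when $d\ge3$.

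\appendix
\section{Auxiliary proofs}

\subsection{Proof of Lemma~\ref{lem:apriori}}\label{app:apriori}

Replace $X$ by $X_{0,t}$ and remove from $\bar S$ the $\eta$-neighbourhoods of the marks. Let $\nu$ be the resulting measure, so that $I_C=\nu(C)$, and let $K_\theta(u,v)$ be the covariance of $X_{0,t}\circ\psi_\theta$. Write $\varpi=\psi_\theta(u)-\psi_\theta(v)$. The embedding condition gives $|\partial_\theta^j\varpi|\le C_j|\varpi|$. Hence, for $j\ge1$,
\[
|\partial_\theta^jK_\theta(u,v)|\le C\int_0^\infty e^r|\varpi|\,\mathbf 1_{e^r|\varpi|\le1}\,dr\le C .
\]
For the same reason, the $\theta$-derivatives of $\ln|\psi_\theta(u)-\psi_\theta(o_i)|$ are bounded. These bounds do not depend on $t$ or $\eta$.

View $U_S$ as a function of the variables $I_C$, and consider quantities of the form
\begin{equation}\label{eq:class}
\E\Big[\partial_{I_{C_1}}\!\cdots\partial_{I_{C_l}}U_S\int_{C_1\times\dots\times C_l}B_\theta(u_1,\dots,u_l)\,\nu(du_1)\cdots\nu(du_l)\Big],
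\end{equation}
where $B_\theta$ is bounded together with its $\theta$-derivatives. The functional $F_S$ is the case $l=0$. A derivative of \eqref{eq:class} in $h$ or in $\theta$ is a finite sum of quantities of the same form. Indeed, differentiating $e^h$ or a weight inserts a bounded function of one integration variable, existing or new. By the Gaussian interpolation formula, differentiating the covariance inserts $\partial_\theta K_\theta(u,v)$ between two distinct such variables. The diagonal terms are cancelled by the normalization of the chaos.

For $j\ge0$ and $x\ge0$ we have $x^j|\partial_x^j(e^{-x}-1)|\le C_j\min(1,x)$. So every derivative of $F_S$ at $h+c$, in directions of supremum norm at most one, is bounded by
\[
C\,\E\prod_{C'\in S}\min\big(1,e^{c+\|h\|_\infty}I^0_{C'}\big),
\]
where $I_{C'}^0$ is the mass for $h=0$. Keep only $r$ disjoint cells, and use their independence together with $\min(1,x)\le x^{p/r}$. The moments $\E[(I_{C'}^0)^{p/r}]$ are bounded uniformly in $(\theta,t,\eta)$ by Jensen's inequality and (G2). Without marks, the first moment is bounded as well.

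Finally let $t\to\infty$ and then $\eta\to0$. The functionals converge pointwise and their derivatives of every order are uniformly bounded. The limit is therefore smooth and satisfies the same bounds.\qed

\subsection{Proof of Lemma~\ref{lem:renewal}}\label{app:renewal}

All the operations below are linear and commute with derivatives in $(\theta,h)$, so we omit these variables.

Put $\cW_n^\circ=\cW_n-\cW_n(0)$. We have $\|Y(L^{-j}\cdot)-Y(0)\|_{C^m}\le CL^{-j}\|Y\|_{C^{m+1}}$. By independence of the $Y_j$ and Fernique's theorem, for all real $p$ and $C_0>0$,
\begin{equation}\label{eq:layers}
\E\Big[e^{p(\cW_n(0)-n\beta)}e^{C_0\|\cW_n^\circ\|_{C^m}}\Big]\le\prod_{j=1}^nL^{-\chi(p)}(1+CL^{-j})\le C'L^{-n\chi(p)} .
\end{equation}
The exponential rate does not depend on $C_0$ or $m$. Apply the bound $H_n=O(e^{pc})$ at the function $\cW_n^\circ$, with the constant $c-n\beta+\cW_n(0)$. This shows that $\cS_\sigma$ converges and is $O(e^{pc})$ for $p\in[p_-,p_+]$.

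If $\sigma+\chi>0$ on all of $[0,A]$, we can insert the expansion of $H_n$ in the same way and sum it term by term, remainder included. This proves the lemma for such $\sigma$, with no new exponent and no increase in degree. For smaller $\sigma$ we argue by downward induction.

Write $H_n=H+L^{-n}\tilde H_n$, with $H=H^{(0)}$ and $(\tilde H_n)$ regular. The second term gives a sum of type $\cS_{\sigma+1}$. It remains to treat
\[
g(c)=\sum_{n\ge1}L^{-n\sigma}\,\E\,H(c-n\beta+\cW_n).
\]
The field $\cW_{n+1}$ is $\cW_n$ plus an independent copy of $Y(L^{-n-1}\cdot)$. Taylor's formula for $\eps\mapsto\E\,H(w+Y(\eps\,\cdot))$ gives
\[
\E\,H\big(w+Y(L^{-n-1}\cdot)\big)=\E\,H\big(w+Y(0)\big)+L^{-n}H_n'(w),
\]
with $(H_n')$ regular. Shifting the index in the sum, we obtain the renewal equation
\[
g=\mathcal Tg+B,\qquad \mathcal Tg(c)=L^{-\sigma}\,\E\,g(c-\beta+Y(0)).
\]
Here $B$ is the term $n=1$ of $g$ plus a translate of a sum of type $\cS_{\sigma+1}$. By the induction hypothesis, $B$ has an expansion below $A$ and is $O(e^{pc})$ for $p\in[p_-,p_+]$.

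The transforms $\hat g(q)=\int_\R e^{-qc}g(c)\,dc$ and $\hat B(q)$ converge for $p_-<\Re q<p_+$. The operator $\mathcal T$ multiplies them by $\mathfrak m(q)=L^{-\sigma-\chi(q)}$, and $|\mathfrak m|<1$ in this strip. Hence
\[
g(c)=B(c)+\frac1{2\pi i}\int_{\Re q=p}e^{qc}\,\frac{\mathfrak m(q)}{1-\mathfrak m(q)}\,\hat B(q)\,dq,\qquad p_-<p<p_+ .
\]
As in \eqref{eq:finitepart}, $\hat B$ continues meromorphically to $p_-<\Re q<A$, with poles at the exponents of $B$. It is bounded on closed substrips away from these poles.

The function $\mathfrak m$ has Gaussian decay on vertical lines. So $1-\mathfrak m$ has finitely many zeros in $p_-<\Re q<A$, and they lie in $\mathcal Z_L$. They are simple, because $\chi'$ vanishes only at the real maximum of $\chi$, where $\mathfrak m<1$.

Move the contour to $\Re q=A'$, with $A'<A$ to the right of all these poles. The residues form an expansion, and the remaining integral is $O(e^{A'c})$. Both are bounded linearly by the coefficients and the remainder of $B$, so they are tame. The degree grows by at most one at each step of the downward induction, and the number of steps is at most $|\sigma|+\max_{[0,A]}|\chi|+1$.\qed

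\begin{thebibliography}{99}\small
\bibitem{BJ} J. Barral and X. Jin. On exact scaling log-infinitely divisible cascades. \emph{Probab. Theory Related Fields} 160 (2014).
\bibitem{Bec} W. Beckner. Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality. \emph{Ann. of Math.} 138 (1993).
\bibitem{BP} N. Berestycki and E. Powell. \emph{Gaussian free field and Liouville quantum gravity}. arXiv:2404.16642.
\bibitem{Bry} D. Brydges. A short course on cluster expansions. Les Houches lectures, 1984.
\bibitem{Cer} B. Cercl\'e. Liouville Conformal Field Theory on even-dimensional spheres. arXiv:1912.09219.
\bibitem{CW} S. Chatterjee and E. Witten. Liouville theory: an introduction to rigorous approaches. arXiv:2404.02001.
\bibitem{DKRV16} F. David, A. Kupiainen, R. Rhodes and V. Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.} 342 (2016).
\bibitem{DHKS} L. Dello Schiavo, R. Herry, E. Kopfer and K.-T. Sturm. Conformally invariant random fields, Liouville quantum gravity measures, and random Paneitz operators on Riemannian manifolds of even dimension. arXiv:2105.13925.
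\bibitem{DE} J. Distler and B. Elshimy. Semiclassical reconstruction of the Toda pole lattice via analytic continuation of the probabilistic approach. arXiv:2609.22717.
\bibitem{FP18} P. Furlan and V. B. Petkova. On some Coulomb gas integrals in higher dimensions. arXiv:1806.03270.
\bibitem{Gol} C. M. Goldie. Implicit renewal theory and tails of solutions of random equations. \emph{Ann. Appl. Probab.} 1 (1991).
\bibitem{GKS} M. Gordina, E. Kopfer and K.-T. Sturm. Semiclassical limit of Polyakov--Liouville measure and $Q$-curvature uniformization on even-dimensional manifolds. arXiv:2606.14443.
\bibitem{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes and V. Vargas. Conformal bootstrap in Liouville theory. \emph{Acta Math.} 233 (2024).
\bibitem{JP} M. Jarnicki and P. Pflug. \emph{Separately analytic functions}. European Mathematical Society, 2011.
\bibitem{Kah} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).
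\bibitem{KLO} A. C. Kislev, T. Levy and Y. Oz. Odd dimensional nonlocal Liouville conformal field theories. arXiv:2206.10884.
\bibitem{KRV} A. Kupiainen, R. Rhodes and V. Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.} 191 (2020).
\bibitem{LO18} T. Levy and Y. Oz. Liouville conformal field theories in higher dimensions. arXiv:1804.02283.
\bibitem{Pol81} A. M. Polyakov. Quantum geometry of bosonic strings. \emph{Phys. Lett. B} 103 (1981).
\bibitem{RZ} G. Remy and T. Zhu. Integrability of boundary Liouville conformal field theory. arXiv:2002.05625.
\bibitem{RV14} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11 (2014).
\bibitem{RV19} R. Rhodes and V. Vargas. The tail expansion of Gaussian multiplicative chaos and the Liouville reflection coefficient. arXiv:1710.02096.
\bibitem{Won} M. D. Wong. Universal tail profile of Gaussian multiplicative chaos. arXiv:1902.04054.
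\end{thebibliography}
\end{document}
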